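# Target Set Selection is NP-hard to approximate within $N^{1-\varepsilon}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Target Set Selection asks for a smallest set of seeds that activates a whole network under threshold dynamics. We prove that it is NP-hard to approximate within $N^{1-\varepsilon}$ on $N$-vertex graphs, for every $\varepsilon>0$. This holds on bipartite graphs of maximum degree three with thresholds 1 and 2, both in the classical model and under every time window constraint. Previously no fixed polynomial factor was known to be NP-hard, and the best bound under an average-case conjecture was $N^{1/2-\varepsilon}$. We prove the same optimal exponent for Minimum Monotone Satisfying Assignment on circuits. Assuming $\mathrm{W}[2]\ne\mathrm{FPT}$, we also obtain polynomial-factor hardness for formulas of depth four and for cascades with a constant number of rounds. The proofs do not use the PCP theorem.

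## 1. Introduction

Let $G$ be an undirected graph on $N$ vertices with thresholds $1\le t(v)\le\deg(v)$, and let $\lambda\in\{1,2,\dots,\infty\}$. A set $S$ of *seeds* is activated in round 0. A vertex $v$ that has not yet been activated is activated in round $r$ if at least $t(v)$ of its neighbours were activated in rounds $r-\lambda,\dots,r-1$. We call $S$ a *target set* if every vertex is eventually activated.

For $\lambda=\infty$, finding a smallest target set is *Target Set Selection* (TSS) [5, 14]. Finite $\lambda$ gives the time window problem of Gargano, Hell, Peters and Vaccaro [9].

*Minimum Monotone Satisfying Assignment* (MMSA) [1, 10] is closely related. Given a circuit of AND and OR gates, it asks for a smallest set of inputs that makes the circuit accept when they are set to 1.

### Previous results

Chen [5] proved that TSS cannot be approximated within $2^{\log^{1-\varepsilon}N}$ unless NP has quasipolynomial-time algorithms. This holds even for bounded degree and thresholds at most two. Gargano et al. [9] proved the same bound on general graphs for every fixed $\lambda$. They also gave exact algorithms for paths, cycles, trees and complete graphs.

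Dinur and Safra [8] showed that MMSA is NP-hard to approximate within $2^{\log^{1-o(1)}N}$, where $N$ is the circuit size. The PCP of Dinur, Harsha and Kindler [7] improves this to $N^{1/(\log\log N)^{O(1)}}$; see [13]. Such bounds transfer to TSS by simulating the circuit [3, 4].

Fixed polynomial factors were known under average-case assumptions. From a planted dense subgraph conjecture, Charikar, Naamad and Wirth [4] obtained $N^{1/2-\varepsilon}$ for TSS and $N^{1/3-\varepsilon}$ for MMSA. They also obtained polynomial hardness for TSS with a bounded number of rounds. Umans [19] proved polynomial-factor NP-hardness for a different version of MMSA, in which the circuit computes a monotone function but may contain negations.

For circuits of fixed depth $d$, Chlamtáč, Makarychev and Vakilian [6] gave $\tilde O(N^{1-\delta_d})$-approximations with $\delta_d\to0$. At depth four their ratio is $\tilde O(N^{1/3})$. Guruswami, Lin, Ren and Zheng [11] ruled out ratios $N^{o(1)}$ at depth four, even for parameterized algorithms, unless $\mathrm W[2]=\mathrm{FPT}$.

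### New results

**Theorem 1.** For every $\varepsilon>0$, it is NP-hard to distinguish the following two cases for an $N$-vertex bipartite graph of maximum degree three with thresholds in $\{1,2\}$.

- **Yes.** Some set of at most $N^\varepsilon$ seeds activates all vertices within $O(\log^3N)$ rounds, for every $\lambda$.
- **No.** For every $\lambda$, every seed set $S$ activates at most $N^\varepsilon|S|$ vertices.

Under quasipolynomial-time reductions, the same holds with $2^{(\log N)^{2/3+\varepsilon}}$ in place of $N^\varepsilon$.

Hence, for every $\lambda$ and every $\varepsilon>0$, the smallest target set is NP-hard to approximate within $N^{1-\varepsilon}$. The exponent is optimal, since seeding all vertices is an $N$-approximation. The degree bound is optimal because paths and cycles are tractable [9].

**Theorem 2.** For every $\varepsilon>0$, it is NP-hard to distinguish monotone circuits of size $N$ that accept some set of at most $N^\varepsilon$ inputs from those that accept no set of fewer than $N^{1-\varepsilon}$ inputs. Size counts inputs, gates and wires.

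**Theorem 3.** There are absolute constants $c>0$ and $r_0$ such that, unless $\mathrm W[2]=\mathrm{FPT}$:

1. No polynomial-time algorithm approximates MMSA within $N^c$ on AND–OR–AND–OR formulas.
2. For $\lambda=\infty$, no polynomial-time algorithm finds a target set at most $N^c$ times as large as the smallest one that finishes within $r_0$ rounds.

All reductions are deterministic. Section 5 also treats uniform thresholds, majority thresholds and bicriteria approximation.

### Method

As in Umans's work [19], we encode a witness as a small set of inputs, in such a way that even a much larger set contains few encodings. The difficulty is to decode without negations.

We merge lists of partial witnesses up a binary tree and prune at each node, a scheme familiar from group testing [17]. Each list member is represented by a short fingerprint. We take an AND over all fingerprint functions, so for soundness it is enough that one of them has no collisions. This use of hashing goes back to Marx [16]. Lin and Zheng [15] combine it with list-recoverable codes for parameterized Set Cover.

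Our main observation is that merging and pruning are both monotone operations on fingerprints, and that one fingerprint function can serve the whole tree. This gives a gap that is nearly linear in the number of inputs (Section 2). Placing a copy of the circuit on every line of a grid makes the gap nearly linear in the total size (Section 3). Section 4 converts the result into a graph.

All constants hidden in $O(\cdot)$ are absolute, and $[n]=\{1,\dots,n\}$.

## 2. A monotone circuit with a large gap

**Proposition 4.** Let $F$ be a simple graph on $[n]$, and let $2\le\kappa\le n$ and $3\le m\le n$. In time $n^{O(m^2)}$ one can construct a monotone circuit $C$ with $M$ inputs and an integer $1\le L\le M$ such that:

1. $M\ge n^{m^2}$ and $M/L\le n^{O(m)}$.
2. If $F$ has a $\kappa$-clique, then $C$ accepts a set of size $n^{O(m)}$.
3. If $F$ has no $\kappa$-clique, then $C$ rejects every set of size less than $L$.

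The circuit has depth $O(\log\kappa)$ with unbounded fan-in. It rejects the empty set and accepts the full set.

### 2.1 The encoding

Choose a prime $q$ with $n^m<q\le2n^m$ and a generator $\gamma$ of $\mathbb F_q^*$. Put
$$h=\lfloor q/n^2\rfloor,\qquad M=q^{m+1},\qquad L=h^{m+1}.$$
Then $M/L\le(2n^2)^{m+1}$, so item 1 holds.

For $x=(x_0,\dots,x_{\kappa-1})\in\mathbb Z^\kappa$, let $f_x(Y)=\sum_i x_iY^i$. For $y\in\mathbb F_q$ define
$$\pi_y(x)=\big(f_x(y),f_x(\gamma y),\dots,f_x(\gamma^{m-1}y)\big)\in\mathbb F_q^m.$$
The encoding of $x$ is the $q$-element set
$$\Gamma(x)=\{(y,\pi_y(x)):y\in\mathbb F_q\}\subseteq\mathbb F_q^{m+1}.$$

The next lemma is a form of the list-recovery bound for folded Reed–Solomon codes used by Guruswami, Umans and Vadhan [12]. We include the proof.

**Lemma 5.** If $S\subseteq\mathbb F_q^{m+1}$ and $|S|<L$, then at most $q^m$ vectors $x\in\{0,\dots,n\}^\kappa$ satisfy $\Gamma(x)\subseteq S$.

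*Proof.* Since $|S|<h^{m+1}$, some nonzero polynomial $Q(Y,Z_0,\dots,Z_{m-1})$ over $\mathbb F_q$, of degree less than $h$ in each variable, vanishes on $S$. If $\Gamma(x)\subseteq S$, then
$$Q\big(Y,f_x(Y),f_x(\gamma Y),\dots,f_x(\gamma^{m-1}Y)\big)$$
has $q$ roots and degree less than $hm\kappa\le q$. It is therefore the zero polynomial.

Choose $\alpha$ in the algebraic closure of $\mathbb F_q$ with $\alpha^{q-1}=\gamma$. Then $\alpha^{q^j}=\gamma^j\alpha$. Hence $\alpha$ has degree $q-1$ over $\mathbb F_q$, and $f_x(\gamma^j\alpha)=f_x(\alpha)^{q^j}$. So $f_x(\alpha)$ is a root of
$$Q^*(Z)=Q(\alpha,Z,Z^q,\dots,Z^{q^{m-1}}).$$

Because $h\le q-1$, substituting $\alpha$ for $Y$ kills no nonzero coefficient of $Q$, and distinct monomials in the $Z_j$ become distinct powers of $Z$. Thus $Q^*$ is nonzero and has degree less than $q^m$. Finally, $x\mapsto f_x(\alpha)$ is injective on $\{0,\dots,n\}^\kappa$, since $\kappa\le n<q$. ∎

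### 2.2 The lists to be computed

The inputs of $C$ are $z_{y,v}$ for $(y,v)\in\mathbb F_q\times\mathbb F_q^m$. We identify an assignment with its set $S\subseteq\mathbb F_q^{m+1}$ of true inputs.

Fix a balanced binary tree with leaves $0,\dots,\kappa-1$. Identify each node with the set $I$ of leaves below it, and call the root $I_*$. For a leaf, put
$$\mathcal L_{\{i\}}=\{ue_i:u\in[n]\},$$
where $e_i$ is the $i$th unit vector. For a node $I$ with children $I'$ and $I''$, put
$$\mathcal P_I=\{x'+x'':x'\in\mathcal L_{I'},\ x''\in\mathcal L_{I''}\},\qquad
\mathcal L_I=\{x\in\mathcal P_I:\Gamma(x)\subseteq S\}.$$
These vectors have entries in $[n]$ on $I$ and zero elsewhere. The lists depend only on $S$. By Lemma 5,
$$|S|<L\quad\Longrightarrow\quad|\mathcal L_I|\le q^m\ \text{ and }\ |\mathcal P_I|\le q^{2m}.\tag{1}$$

Choose a prime $q'$ with $\kappa^2q^{4m}<q'\le2\kappa^2q^{4m}$. For $r\in\mathbb F_{q'}$, define the *fingerprint*
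$$\varphi_r(x)=\sum_i x_ir^i\in\mathbb F_{q'}.$$
Call $r$ *separating* for $S$ if $\varphi_r$ is injective on each $\mathcal P_I$.

Two distinct vectors in $\mathcal P_I$ have the same fingerprint for fewer than $\kappa$ values of $r$. There are fewer than $\kappa$ internal nodes. So (1) gives
$$|S|<L\quad\Longrightarrow\quad\text{some }r\text{ is separating for }S.\tag{2}$$

### 2.3 The circuit

A *probe* is either one of the maps $\pi_y$ or one of the maps
$$\pi_{ij}(x)=(x_i,x_j)\in\mathbb F_q^2\qquad(i<j).$$
All probes and fingerprints are additive.

For each $r\in\mathbb F_{q'}$ we build the following gates. Here $a$ ranges over $\mathbb F_{q'}$, $\pi$ over the probes, and $v$ over the codomain of $\pi$.

At a leaf $I$, the gate $\mathsf{List}^r_I(a,\pi,v)$ is a constant. It is 1 exactly when some $x\in\mathcal L_I$ has $\varphi_r(x)=a$ and $\pi(x)=v$. At an internal node, put
$$
\begin{aligned}
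\mathsf{Cand}^r_I(a,\pi,v)&=\bigvee_{\substack{a'+a''=a\\v'+v''=v}}\Big(\mathsf{List}^r_{I'}(a',\pi,v')\wedge\mathsf{List}^r_{I''}(a'',\pi,v'')\Big),\\
\mathsf{Keep}^r_I(a)&=\bigwedge_{y\in\mathbb F_q}\ \bigvee_{v\in\mathbb F_q^m}\Big(\mathsf{Cand}^r_I(a,\pi_y,v)\wedge z_{y,v}\Big),\\
\mathsf{List}^r_I(a,\pi,v)&=\mathsf{Cand}^r_I(a,\pi,v)\wedge\mathsf{Keep}^r_I(a).
\end{aligned}
$$

**Lemma 6.** The following hold for every $S$, $r$, $I$ and $\pi$.

(a) If $x\in\mathcal L_I$, then $\mathsf{List}^r_I(\varphi_r(x),\pi,\pi(x))=1$.

(b) If $r$ is separating and $\mathsf{List}^r_I(a,\pi,v)=1$, then some $x\in\mathcal L_I$ has $\varphi_r(x)=a$ and $\pi(x)=v$.

*Proof.* Both statements hold at the leaves. Let $I$ be internal, and assume them for its children.

(a) Let $x\in\mathcal L_I$. By induction and additivity, $\mathsf{Cand}^r_I(\varphi_r(x),\pi,\pi(x))=1$ for every probe $\pi$. Since $\Gamma(x)\subseteq S$, we have $z_{y,\pi_y(x)}=1$ for every $y$. Hence $\mathsf{Keep}^r_I(\varphi_r(x))=1$, which proves (a).

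(b) By induction and additivity, every true gate $\mathsf{Cand}^r_I(a,\pi',v')$ has a witness in $\mathcal P_I$, that is, a vector with fingerprint $a$ on which $\pi'$ takes the value $v'$. Since $r$ is separating, all true gates with the same $a$ have the same witness.

Suppose $\mathsf{List}^r_I(a,\pi,v)=1$, and let $x$ be the witness for $a$. Then $\pi(x)=v$. In $\mathsf{Keep}^r_I(a)$, the only term of the $y$th disjunction that can be true is the one indexed by $\pi_y(x)$. Hence $(y,\pi_y(x))\in S$ for all $y$, and so $x\in\mathcal L_I$. ∎

*Proof of Proposition 4.* Define
$$C_0=\bigwedge_{r\in\mathbb F_{q'}}\ \bigvee_{a\in\mathbb F_{q'}}\ \bigwedge_{i<j}\ \bigvee_{(u,u'):\,uu'\in E(F)}\mathsf{List}^r_{I_*}\big(a,\pi_{ij},(u,u')\big).$$

Suppose the entries of $x\in[n]^\kappa$ form a $\kappa$-clique. Let $x_I$ agree with $x$ on $I$ and vanish elsewhere. Let $S$ be the union of the sets $\Gamma(x_I)$ over all internal nodes $I$. Then $|S|\le\kappa q=n^{O(m)}$, and $x_I\in\mathcal L_I$ for every $I$, by induction. For each $r$, take $a=\varphi_r(x)$. Lemma 6(a) shows that $C_0$ accepts $S$.

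Conversely, suppose $C_0$ accepts a set $S$ with $|S|<L$. By (2) there is a separating $r$. Fix a value $a$ that satisfies the disjunction for this $r$. By Lemma 6(b), for each $i<j$ some vector in $\mathcal L_{I_*}$ has fingerprint $a$ and has adjacent vertices as its $i$th and $j$th entries. These vectors all coincide, because $r$ is separating. So $F$ has a $\kappa$-clique.

Let $C$ be the OR of $C_0$ with the AND of all inputs. This preserves items 2 and 3, since $L\le M$. The circuit $C$ accepts the full set. It rejects the empty set, on which all $\mathsf{Keep}$ gates are 0. As $C$ is not constant, the constant gates can be propagated away.

Each level of the tree adds constant depth. The size and the construction time, including the search for $q$, $\gamma$ and $q'$, are $q^{O(m)}=n^{O(m^2)}$. ∎

*Proof of Theorem 2.* Write $\operatorname{opt}$ for the least size of an accepted set. Let $C^{(1)}=C$. Obtain $C^{(j+1)}$ from $C$ by replacing each input with a copy of $C^{(j)}$ on fresh inputs, as in the self-improvement argument of [1]. Since the copies are disjoint, $\operatorname{opt}(C^{(m)})=\operatorname{opt}(C)^m$.

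The size $N$ of $C^{(m)}$ satisfies $n^{m^3}\le M^m\le N\le M^mn^{O(m^2)}$. If $F$ has a $\kappa$-clique, the optimum is at most $n^{O(m^2)}\le N^{O(1/m)}$. Otherwise it is at least
$$L^m\ge M^m/n^{O(m^2)}\ge N^{1-O(1/m)}.$$
Taking $m$ to be a large constant gives a polynomial-time reduction from Clique. ∎

## 3. From a circuit to a cascade

In TSS, seeds may be placed anywhere, including on the output gate. In addition, every vertex must be activated, and finite windows require signals to arrive together. We handle these three issues in an intermediate model.

A *network* is a directed graph together with a family of disjoint triples of nodes. Starting from a seed set, an inactive node becomes active in the next round if it has an active in-neighbour, or if it belongs to a triple with two active members. Nodes stay active forever.

A seed set is *synchronous* if it activates all nodes and, in each triple, some two members are activated in the same round.

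**Proposition 7.** Given $F,\kappa,m$ as in Proposition 4, one can construct in time $n^{O(m^3)}$ a network with at least $n^{m^3}$ nodes and with in- and out-degrees $n^{O(m^2)}$ such that:

1. If $F$ has a $\kappa$-clique, there is a synchronous seed set of size $n^{O(m^2)}$ that finishes in $O(m^3\log^2n)$ rounds.
2. Otherwise, every seed set $X$ activates at most $n^{O(m^2)}|X|$ nodes.

### 3.1 Construction

Take the circuit $C$ of Proposition 4. Replace large gates by binary trees, and pad with gates of the form $g\vee g$. We may then assume that the inputs form layer 0, that every gate has two incoming wires from the preceding layer, and that the output is the only gate in the last layer $H$. The size is still $n^{O(m^2)}$, and $H=O(m^2\log^2n)$.

The network has a node for each *point* of the grid $[M]^m$. A *line* is a set of $M$ points obtained by fixing all coordinates but one. The free coordinate identifies the points of a line with the inputs of $C$.

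Each line has its own *gadget*, which is a copy of $C$ reading the points of that line. For each gate $g$ with predecessors $a$ and $b$, the gadget has three nodes $g,g^1,g^2$ and the arcs $a\to g^1$ and $b\to g^2$. In addition:

- If $g$ is an OR gate, add the arcs $g^1\to g$ and $g^2\to g$.
- If $g$ is an AND gate, make $\{g^1,g^2,g\}$ a triple.

Finally, add arcs from the output node $o$ to all other nodes of its gadget and to all points of its line. Each gadget has $s=n^{O(m^2)}$ nodes, so the bounds on size and degree hold.

Consider a gadget that contains no seed. The node $g$ of an AND gate has no incoming arc except possibly from $o$. So, until $o$ is active, $g$ can be activated only after both $g^1$ and $g^2$, and signals move only forwards through the circuit. In particular:

$(*)$ *In a gadget without seeds, $o$ can be activated only after the active points of the line form a set accepted by $C$.*

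### 3.2 Proof of item 1

Let $C$ accept $A\subseteq[M]$, where $|A|=n^{O(m)}$, and put $T=2H+1$.

First consider a single line whose gadget has no seed. Suppose its points indexed by $A$ are all activated in round $\tau$, and its other points are not activated before round $\tau+T$. Evaluate $C$ on $A$.

A true gate in layer $j$ is activated in round $\tau+2j$. A node $g^1$ or $g^2$ of that layer whose predecessor is true is activated in round $\tau+2j-1$. Thus $o$ is activated in round $\tau+2H$. All remaining nodes of the gadget and points of the line are activated in round $\tau+T$.

For a true AND gate, $g^1$ and $g^2$ are activated together. For a false AND gate, $g$ and at least one of $g^1,g^2$ are activated together in round $\tau+T$. So every triple of this gadget meets the synchrony condition.

Now seed the set $A^m$, which has size $n^{O(m^2)}$. Define the *weight* of a point as the number of its coordinates outside $A$. Define the weight of a line as the number of its fixed coordinates outside $A$. We claim that, at the end of round $wT$:

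- the active points are those of weight at most $w$, and those of weight $w$ have just been activated;
- the gadgets of lines of weight less than $w$ are fully active, and all other gadgets are fully inactive.

This is true for $w=0$. Assume it for $w$. Lines of weight less than $w$ are already fully active. On a line of weight $w$, exactly the points indexed by $A$ are active, and they have just been activated. Lines of larger weight have no active point.

A signal needs $2H$ rounds to reach an output, so no new point is activated before round $(w+1)T$. The analysis of a single line therefore applies to every line of weight $w$. The remaining points of these lines are exactly the points of weight $w+1$. This proves the claim for $w+1$.

Every line has weight at most $m-1$. So the seed set is synchronous and finishes by round $mT=O(m^3\log^2n)$.

### 3.3 Proof of item 2

We need a bound for *line percolation* [2]. It is a discrete analogue of the closure inequality of Nie and Wang [18].

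**Lemma 8.** Let $Y\subseteq[M]^m$. Let $Z$ be the smallest superset of $Y$ that contains every line it meets in at least $L$ points. Then $|Z|\le(M/L)^m|Y|$.

*Proof.* For $a\in[M]$, let $\nu(a)=(1,a,\dots,a^{L-1})\in\mathbb R^L$. Any $L$ of these vectors form a basis. For a point $p$, put $\nu(p)=\nu(p_1)\otimes\cdots\otimes\nu(p_m)$. Let $W$ be the span of $\nu(Y)$.

The vectors of any $L$ points of a line span the vectors of the whole line. Hence $\nu(Z)\subseteq W$.

If $B_1,\dots,B_m\subseteq[M]$ each have size $L$, then the vectors of the points of $B_1\times\cdots\times B_m$ are linearly independent. Therefore
$$|Z\cap(B_1\times\cdots\times B_m)|\le\dim W\le|Y|.$$
For independent uniformly random $B_i$, the left side has expectation $(L/M)^m|Z|$. ∎

Suppose $F$ has no $\kappa$-clique, and let $X$ be any seed set. Let $Y$ consist of the points in $X$ together with all points of every line whose gadget meets $X$. Then $|Y|\le M|X|$. Define $Z$ as in Lemma 8.

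We claim that no point outside $Z$ is ever activated. Otherwise, consider an earliest such point. It is activated by the output of the gadget of some line not contained in $Z$. That gadget has no seed. The line meets $Z$ in fewer than $L$ points, so it has had fewer than $L$ active points. This contradicts $(*)$ and Proposition 4.

A gadget with an active node either contains a seed or has an active point on its line. In both cases its line meets $Z$. Each point lies on $m$ lines, so the number of active nodes is at most
$$(1+ms)|Z|\le(1+ms)(M/L)^mM|X|=n^{O(m^2)}|X|.$$
This completes the proof of Proposition 7. ∎

## 4. Undirected graphs of degree three

**Lemma 9.** Consider a network in which every node is incident to an arc and all in- and out-degrees are at most $d$. Put $\eta=1+\lceil\log_2d\rceil$. One can construct in polynomial time a bipartite graph $G$ of maximum degree three, with thresholds in $\{1,2\}$ and with between 1 and $O(d\eta)$ vertices per node, such that:

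1. A synchronous seed set $X$ that finishes in $r$ rounds gives a set of $|X|$ vertices that activates all of $G$ in $O(\eta(r+1))$ rounds, for every $\lambda$.
2. If every seed set $X$ activates at most $R|X|$ nodes, then every seed set $S$ activates $O(d\eta R|S|)$ vertices of $G$, for every $\lambda$.

Every vertex of threshold two has degree three.

*Proof.* **Construction.** Replace each node $v$ by a tree $T_v$ with root $c_v$ and all leaves at depth $\eta$. The root has up to three children, each starting one branch:

- a binary *in-branch*, with one leaf, called a *head*, for each arc entering $v$;
- a binary *out-branch*, with one leaf, called a *tail*, for each arc leaving $v$;
- a path, if $v$ belongs to a triple.

Branches without leaves are omitted. For each arc, add two *twins*, each adjacent to the tail and the head of that arc. This is the usual one-way gadget; compare [3, 5]. For each triple, add a *junction* adjacent to the ends of its three paths. Heads and junctions have threshold 2, and all other vertices have threshold 1.

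The degree claims are immediate. To see that $G$ is bipartite, give twins and junctions depth $\eta+1$ and colour by the parity of the depth.

We say that $v$ *owns* $T_v$ and the twins of its outgoing arcs. Each junction is owned by one member of its triple. Each node owns $O(d\eta)$ vertices.

**Simulation for $\lambda=\infty$.** Seed the roots $c_v$ with $v\in X$, and let $\tau$ denote activation times, possibly infinite.

The twins of an arc $u\to v$ have the same neighbours, so they are activated together. The head needs at least one twin, so it is activated exactly one round after them. In particular, the head never helps to activate the twins. The out-branch of $u$ is therefore entered only from $c_u$, and the head is activated at time $\tau(c_u)+\eta+2$.

Until a junction is active, its three paths can be entered only from their roots. So the junction is activated at time $\mu+\eta+1$, where $\mu$ is the median of the activation times of the three roots.

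A root $c_v$ with $v\notin X$ is reached either from a head, in $\eta$ more rounds, or from its junction, in $\eta+1$ more rounds. Hence
$$\tau(c_v)=2\eta+2+\min\Big\{\min_{u\to v}\tau(c_u),\ \mu_v\Big\}.$$
Here $\mu_v$ is the median for the triple of $v$, or $\infty$ if $v$ is in no triple.

The activation times $\sigma$ in the network satisfy the same recurrence with 1 in place of $2\eta+2$. Induction on time gives
$$\tau(c_v)=(2\eta+2)\,\sigma(v).\tag{3}$$

**Item 1.** Let $X$ be synchronous. By (3), all roots are activated by round $(2\eta+2)r$. All other vertices follow within $\eta+2$ rounds.

We claim that every non-seed vertex $w$ has at least $t(w)$ neighbours activated exactly in round $\tau(w)-1$. This is automatic for threshold 1. For a head, the twins are such neighbours. For a junction, two of the three roots are activated together. Their common time is the median $\mu$, so the ends of their paths are both activated in round $\mu+\eta$. This proves the claim.

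It follows by induction on rounds that the process is the same for every $\lambda\ge1$.

**Item 2.** A vertex activated under a finite window is also activated when $\lambda=\infty$. So assume $\lambda=\infty$.

Every vertex can be activated by seeding at most two roots: two for a junction, and one otherwise. Given $S$, choose $X$ with $|X|\le2|S|$ whose roots activate all of $S$. These roots then activate everything that $S$ does.

If a vertex is activated, then so is the root of its owner, through a path of threshold-one vertices. By (3), at most $2R|S|$ roots are activated. Each of the corresponding nodes owns $O(d\eta)$ vertices. ∎

## 5. Proof of Theorem 1 and consequences

Apply Lemma 9 to the network of Proposition 7. Here $d=n^{O(m^2)}$ and $\eta=O(m^2\log n)$. In time $n^{O(m^3)}$ we obtain a graph with $N\ge n^{m^3}$ vertices and a number $R=n^{O(m^2)}$ with the following properties.

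- If $F$ has a $\kappa$-clique, one set of at most $R$ seeds activates the graph for every $\lambda$. It does so within $O(m^5\log^3n)=O(\log^3N)$ rounds.
- Otherwise, every seed set $S$ activates at most $R|S|$ vertices, for every $\lambda$.

We have $R\le N^{O(1/m)}$. A large constant $m$ therefore gives the NP-hardness statement.

For the last statement, take $m=\lceil(\log n)^a\rceil$ with $a$ constant. The reduction runs in quasipolynomial time, and
$$\log R=O\big((\log N)^{(2a+1)/(3a+1)}\big).$$
The exponent tends to $2/3$ as $a$ grows. ∎

**Corollary 10.** Fix $\varepsilon>0$.

1. Classical TSS is NP-hard to approximate within $N^{1-\varepsilon}$ when all thresholds equal a fixed $r\ge2$. This is the minimum contagious set problem of $r$-neighbour bootstrap percolation.
2. The same holds for simple majority thresholds and for strict majority thresholds.
3. Fix any $\lambda$, and let $\alpha,\beta\ge1$ satisfy $\alpha\beta\le N^{1-\varepsilon}$. Given a graph with a target set of size $k$, it is NP-hard to find at most $\alpha k$ seeds that activate at least $N/\beta$ vertices.

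*Proof.* For item 1, add $r-1$ new vertices to the graph of Theorem 1, and join each old vertex $v$ to $r-t(v)$ of them.

For item 2, add two new vertices, and join each threshold-one vertex of degree $d$ to $d-1$ of them. Such a vertex now has degree $2d-1$ and majority threshold $d$. The threshold-two vertices have degree three, so they already have majority thresholds.

In both cases, seeding the new vertices reproduces the original process on the old vertices. Since adding seeds never hurts when $\lambda=\infty$, the optimum changes by at most an additive constant.

For item 3, use Theorem 1 with $\varepsilon/3$. In the Yes case there is a target set of size $k\le N^{\varepsilon/3}$. In the No case, $\alpha N^{\varepsilon/3}$ seeds activate at most $\alpha N^{2\varepsilon/3}<N/\beta$ vertices. ∎

## 6. Depth four and constantly many rounds

The circuit of Section 2 has depth $O(\log\kappa)$. To prove Theorem 3 we replace its recursion by an incompressibility argument. A string of $\ell$ bits can record a random string $y$ on one set of $\ell$ coordinates, but not on two very different such sets. Such a string therefore commits to one set. The strings for $\kappa$ sets can overlap in the same pattern as the sets themselves, so together they are no longer than $y$.

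We reduce from the $\mathrm W[2]$-complete problem of deciding whether a graph $F$ on $[n]$ has a dominating set of size at most $\kappa$. Assume $\kappa<n$ and $n\ge17$. Write $N_F[v]$ for the closed neighbourhood of $v$.

### 6.1 The formulas

Let $g$ be the power of two with $n^2\le g<2n^2$. Put $\ell=16\log_2g$ and $k=16\ell$. Thus $2^\ell=g^{16}$, $2^k=g^{256}$ and $g>258$.

Choose $\ell$-element sets $E_1,\dots,E_n\subseteq[k]$ with pairwise intersections of size at most $\ell/2$. To find them, identify $[k]$ with $[\ell]\times[16]$ and greedily choose graphs of functions $[\ell]\to[16]$. Each choice excludes at most $2^\ell16^{\ell/2}=8^\ell$ of the $16^\ell$ functions. So at least $2^\ell\ge n$ choices can be made, in polynomial time.

A *pattern* is a tuple $B=(B_1,\dots,B_\kappa)$ of $\ell$-element subsets of $[k]$. Up to permutations of $[k]$, a pattern is determined by the sizes of the regions of its Venn diagram. We can therefore list at most $(k+1)^{2^\kappa}$ representatives. Since $k=O(\log n)$, this number is at most $f(\kappa)\,n$ for a computable function $f$.

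For each representative $B$ we build a formula $\Phi_B$ with two kinds of variables:

- $w[a,b]$, for $a,b\in\mathbb F_2^k$;
- $z_e[i,\xi,u,\zeta]$, for $e\in[2^{k-\ell}]$, $i\in[\kappa]$, $\xi\in\mathbb F_2^{B_i}$, $u\in[n]$ and $\zeta\in\mathbb F_2^{E_u}$.

The index $e$ only serves to balance the costs of the two kinds. With $x,y,a_j,b_j$ ranging over $\mathbb F_2^k$, put
$$
\Phi_B=\bigwedge_{e,\,y,\,a_1,\dots,a_{257}}\ \ \bigvee_{x,\,b_1,\dots,b_{257}}
\Bigg(\bigwedge_{j=1}^{257}\big(w[a_j,b_j]\wedge w[x+a_j,\,y+b_j]\big)\ \wedge\ \bigwedge_{v\in[n]}\ \bigvee_{\substack{i\in[\kappa]\\u\in N_F[v]}}z_e\big[i,\,x|_{B_i},\,u,\,y|_{E_u}\big]\Bigg).
$$
This is an AND–OR–AND–OR formula. Its size is $n^{O(1)}$, with an exponent independent of $\kappa$.

**Lemma 11.** If $F$ has a dominating set of size at most $\kappa$, then some $\Phi_B$ accepts a set of size $(\kappa+1)2^k$. Otherwise, no $\Phi_B$ accepts a set of size at most $g2^k$.

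*Proof.* Suppose $u_1,\dots,u_\kappa$ dominate $F$. There are a representative $B$ and a permutation $\theta$ of $[k]$ with $\theta(B_i)=E_{u_i}$ for all $i$. Set $w[a,b]=1$ when $a=b\circ\theta$. Set $z_e[i,\xi,u,\zeta]=1$ when $u=u_i$ and $\xi=\zeta\circ\theta|_{B_i}$. This makes $(\kappa+1)2^k$ variables true. The choices $x=y\circ\theta$ and $b_j=a_j\circ\theta^{-1}$ satisfy the formula.

Now suppose that $F$ has no such dominating set, but that $\Phi_B$ accepts a set of size at most $g2^k$. Fix $e$ for which at most $g2^\ell$ of the variables $z_e[\cdot]$ are true.

*Step 1: $x$ nearly determines $y$.* Call $a\in\mathbb F_2^k$ *heavy* if more than $g^2$ variables $w[a,\cdot]$ are true. At most a $1/g$ fraction of the vectors are heavy.

Choose $a_1,\dots,a_{257}$ independently and uniformly. The probability that some $a_j$ is heavy is at most $257/g$. The probability that, for some $x$, all the vectors $x+a_j$ are heavy is at most $2^kg^{-257}=1/g$. Since $g>258$, we can fix the $a_j$ so that neither event occurs.

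For each $y$, choose a true term of the corresponding disjunction, and call its first index $x(y)$. Given $x$, fix $j$ such that $x+a_j$ is not heavy. If $x(y)=x$, then there are at most $g^2$ possibilities for $b_j$ and at most $g^2$ for $y+b_j$. So the map $y\mapsto x(y)$ is at most $g^4$-to-one.

*Step 2: crowded cells are rarely used.* A *cell* is a pair $(i,\xi)$ with $\xi\in\mathbb F_2^{B_i}$. Its *entries* are the pairs $(u,\zeta)$ for which $z_e[i,\xi,u,\zeta]=1$. A vector $x$ *uses* the cells $(i,x|_{B_i})$ for $i\in[\kappa]$.

Call a cell *crowded* if it has more than $g^6$ entries. There are at most $2^\ell g^{-5}$ crowded cells, and each is used by a $2^{-\ell}$ fraction of all $x$. By Step 1, $x(y)$ uses a crowded cell for at most a $1/g$ fraction of all $y$.

*Step 3: the other cells cannot account for the remaining $y$.* Fix $y$ such that $x(y)$ uses no crowded cell. Consider the vertices $u$ for which $(u,y|_{E_u})$ is an entry of a cell used by $x(y)$. They dominate $F$, so there are more than $\kappa$ of them. Hence some uncrowded cell has two entries $(u,y|_{E_u})$ and $(u',y|_{E_{u'}})$ with $u\ne u'$.

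There are at most $g2^\ell\cdot g^6$ pairs of entries that share an uncrowded cell. A pair with $u\neq u'$ prescribes $y$ on $|E_u\cup E_{u'}|\ge3\ell/2$ coordinates. So these pairs account for at most a fraction
$$g^72^\ell\cdot2^{-3\ell/2}=1/g$$
of all $y$. Steps 2 and 3 together give $1\le2/g$, a contradiction. ∎

### 6.2 Proof of Theorem 3

**Item 1.** The gap in Lemma 11 is $g/(\kappa+1)\ge n$. This is at least $N^c$ for an absolute constant $c>0$. Running an $N^c$-approximation on every $\Phi_B$ would therefore decide Dominating Set in fixed-parameter tractable time.

**Item 2.** Put $K=g2^k$. We convert each $\Phi_B$ into a graph by the standard replication of gates [3, 4].

Take one vertex for each variable, with threshold $2K+1$. Take $2K+1$ copies of the gates. An OR gate has threshold 1, and an AND gate has threshold equal to its fan-in. Add a wire from the output of each copy to every variable.

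Replace each wire by a tail, two twins and a head, as in Lemma 9. The tail is adjacent to the source of the wire, and the head is adjacent to its destination. Every non-variable vertex belongs to exactly one copy, and the graph has $n^{O(1)}$ vertices.

Seeding a set accepted by $\Phi_B$ activates all outputs, then all variables, and then all other vertices. This takes a constant number of rounds.

Conversely, suppose $\Phi_B$ rejects every set of size at most $K$, and place at most $K$ seeds. Some variable is not a seed, since $\Phi_B$ accepts the full set. Suppose an unseeded variable is activated, and let $v$ be an earliest one.

Before $v$ is activated, the output of every copy without seeds is inactive. So $v$ has at most $K$ active neighbouring heads. A tail adjacent to $v$ can be active before $v$ only if its wire contains a seed. So $v$ has at most $K$ active neighbouring tails. The total is below the threshold $2K+1$, a contradiction.

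Thus no target set has size at most $K$, and the gap of Lemma 11 is preserved. Decreasing $c$ if necessary completes the proof. ∎

Theorem 2 concerns circuits of unbounded depth. Our arguments do not show that a polynomial factor is NP-hard for formulas, and they do not determine the best exponent at a fixed depth.
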